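# Exploiting Numerical Sparsity for Matrix Games: Accelerated Running Times Without Dimension Factors

Claude

*Autonomous unpublished manuscript*

## Abstract

We give faster algorithms for zero-sum matrix games and linear programs with sparse or numerically sparse matrices. For $A\in\mathbb R^{m\times n}$, let $N=\mathrm{nnz}(A)+m+n$ and let $L_p$ be the largest $\ell_p$ norm of a row or column of $A$.

For every $p\in[2/3,2]$, we compute an $\epsilon$-approximate equilibrium in expected time $\tilde O(N+(L_p/\epsilon)^{4p/(p+2)})$. Previously this was known only for $p=2$. For payoffs in $[-1,1]$ with at most $s$ nonzeros per row and column, we obtain $\tilde O(N+s^{3/2}/\epsilon)$. The best previous bounds of this kind were $\tilde O(N+s/\epsilon^2)$ and $\tilde O(N+\sqrt{Ns}/\epsilon)$. For constant $s$, the range of accuracies solvable in nearly linear time grows from $\epsilon\ge N^{-1/2}$ to $\epsilon\ge N^{-1}$.

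We also give a bound for arbitrary sparsity patterns that is never worse than those of the known variance-reduced coordinate methods, up to logarithmic factors. The same improvements hold for linear programs with $\ell_1$-bounded solutions.

## 1 Introduction

Solving a zero-sum matrix game is a basic problem in optimization and learning. It captures linear programming, boosting and $\ell_\infty$ regression, and it is a standard test of new first-order methods.

When the payoff matrix is sparse, there are two kinds of fast algorithms. Stochastic coordinate methods read the input and then run for a time that is essentially independent of the dimension, but proportional to $1/\epsilon^2$. Accelerated methods achieve the rate $1/\epsilon$, but multiply it by a polynomial in the dimension. Carmon, Jin, Sidford and Tian [8] reduced this factor to $\sqrt N$, and we know of no later reduction.

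This difference matters because sparse games call for small $\epsilon$. In an $n\times n$ game with bounded payoffs and a constant number of nonzeros per row and column, the uniform strategies already have error $O(1/n)$. Just beyond that accuracy, the two kinds of algorithms take time about $n^2$ and $n^{3/2}$.

To our knowledge it was open whether the rate $1/\epsilon$ can be achieved with no polynomial dimension factor. We show that it can.

Our starting point is an idea that Gupta and Sidford [13] used for regression and eigenvector computation. Inside a variance-reduced method, they sample individual matrix entries, treat the large entries separately, and sample the small ones by squared magnitude. Numerical sparsity then bounds the added variance. We bring this idea to games and combine it with a form of variance reduction that needs no periodic pass over the matrix.

### 1.1 The Problems

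For a matrix $A$, let $L_p(A)$ be the maximum of $(\sum_j|a_j|^p)^{1/p}$ over all rows and columns $a$ of $A$, and write $L_p=L_p(A)$. Let $\Delta_n$ denote the probability simplex.

**Definition 1 (Matrix Game Problem).** Given $A\in\mathbb R^{m\times n}$, $b\in\mathbb R^m$ and $c\in\mathbb R^n$, let $f(x,y)=y^\top Ax+c^\top x-b^\top y$. A pair $(x,y)\in\Delta_n\times\Delta_m$ is an *$\epsilon$-approximate solution* if
$$\mathrm{gap}(x,y):=\max_{y'\in\Delta_m}f(x,y')-\min_{x'\in\Delta_n}f(x',y)\le\epsilon .$$

The vectors $b$ and $c$ may be dense.

**Definition 2 (Linear Programming Problem).** Suppose that $\mathrm{OPT}=\min\{c^\top x: Ax\le b,\ x\ge0\}$ has optimal primal and dual solutions whose $\ell_1$ norms are at most given numbers $R_x,R_y>0$. A vector $x\ge0$ is an *$\epsilon$-approximate solution* if $c^\top x\le \mathrm{OPT}+\epsilon$ and $Ax\le b+(\epsilon/R_y)\mathbf 1$.

Let $B$ be the largest absolute entry of $A,b,c$ in the game being solved. The notation $\tilde O$ hides factors polylogarithmic in $m+n$ and $2+B/\epsilon$. Real arithmetic, $\exp$, $\ln$ and drawing a uniform random number have unit cost. Our algorithms always return correct answers, and their running times are bounded in expectation.

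### 1.2 Our Results

#### 1.2.1 Matrix Games

For every $p\in[2/3,2]$ we achieve the running time
$$\tilde O\left(N+(L_p/\epsilon)^{\frac{4p}{p+2}}\right)$$
(Theorem 11). The endpoint $p=2$ is a result of [8]. Two other cases illustrate the gain.

*Sparse games.* If the payoffs lie in $[-1,1]$ and each row and column has at most $s$ nonzeros, then $L_{2/3}\le s^{3/2}$. We obtain
$$\tilde O\left(N+\frac{s^{3/2}}{\epsilon}\right)\qquad\text{in place of}\qquad \tilde O\left(N+\min\left\{\frac{s}{\epsilon^2},\frac{\sqrt{Ns}}{\epsilon}\right\}\right).$$
For an $n\times n$ matrix with $N=\Theta(ns)$, the coefficient of $1/\epsilon$ falls by a factor of $\sqrt{n/s}$.

*Numerically sparse games.* Suppose every row and column $a$ has $\|a\|_2\le1$ and numerical sparsity $\|a\|_1^2/\|a\|_2^2\le s$. Taking $p=1$ gives $\tilde O(N+s^{2/3}\epsilon^{-4/3})$, even if every entry is nonzero. For constant $s$ this is nearly linear when $\epsilon\ge N^{-3/4}$, compared with $\epsilon\ge N^{-1/2}$ before.

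Both cases follow from a bound for arbitrary sparsity patterns (Theorem 10). If a matrix $H$ has $d_i$ nonzeros in row $i$ and $d'_j$ nonzeros in column $j$, define the spectral norm
$$\Lambda(H)=\left\|\left(|H_{ij}|\sqrt{d_i+d'_j}\right)_{ij}\right\|_2 .$$
We solve every game in time $\tilde O(N+\Lambda(A)/\epsilon)$. Bounding this spectral norm by the Frobenius norm gives $\Lambda(A)\le\sqrt{2N}L_2$, which recovers the accelerated bounds of [7, 8].

We do not prove a lower bound, but lowering our exponent would require progress on dense games. A dense $n\times n$ game with payoffs in $[-1,1]$ has $L_p\le n^{1/p}$. So an exponent below $4p/(p+2)$, for any one $p$, would solve all such games in time $\tilde O(n^2)$ at accuracy $n^{-1/2-\Omega(1)}$. As far as we know, the threshold $n^{-1/2}$ has not moved since Grigoriadis and Khachiyan [11].

#### 1.2.2 Linear Programming

For linear programs we achieve $\tilde O(N+(R_xR_yL_p/\epsilon)^{4p/(p+2)})$ (Theorem 12). Write $\gamma=R_xR_y/\epsilon$. For sparse matrices as above, this is $\tilde O(N+s^{3/2}\gamma)$, whereas the methods of [8] give $\tilde O(N+\min\{s\gamma^2,\sqrt{Ns}\,\gamma\})$. The same improvement holds for $\ell_\infty$ regression over an $\ell_1$ ball.

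### 1.3 Overview of Our Approach

Ignore the simplex constraints for now, and write the game using a skew-symmetric matrix $M$ and a vector $q$. The flow $\frac{d}{dt}\ln z=q+Mz$ has two useful properties:

- The integral of each coordinate of $q+Mz$ is the change in a logarithm, so it stays small.
- The total mass $\mathbf 1^\top z$ changes at rate $q^\top z$, because $z^\top Mz=0$.

Together they imply that, while the mass stays bounded, the average of $z$ over time $\tilde O(1/\epsilon)$ is an approximate solution. Our goal is to simulate one unit of time at a cost independent of the dimension.

Each coordinate $u$ sends sampled entries to its neighbors at a rate proportional to $z_u$. The work therefore depends on the total mass and not on the number of coordinates. As in [13], small entries are sampled by squared magnitude, which is cheap for numerically sparse matrices.

Large entries need variance reduction, so for them we sample only the difference between $z_u$ and a snapshot $\bar z_u$. The methods of [7, 8] refresh all snapshots together at cost $N$, and this is the source of their factor $\sqrt N$. We refresh one coordinate at a time, using two rules.

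1. A coordinate of degree $d$ is refreshed about once for every $d$ samples it *receives*. Refreshing then costs no more than sampling.
2. A refresh replaces *both* $z_u$ and $\bar z_u$ by their geometric mean. This preserves their product and lowers their sum by $h_u=(\sqrt{z_u}-\sqrt{\bar z_u})^2$.

Noise sent from $u$ to $v$ adds mass at a rate proportional to $z_vh_u$. Samples sent from $v$ to $u$ trigger refreshes, which remove mass at a rate also proportional to $z_vh_u$. The variance is thus cancelled separately on each large entry, and both properties of the flow survive.

Finally, the two simplex constraints are dense, so we keep them out of the flow. We handle their two multipliers with a cutting plane method in the plane.

### 1.4 Previous Results

#### 1.4.1 Matrix Game Algorithms

Table 1 lists the best running times we know of. For $n\times n$ games of constant sparsity, ours is polynomially smaller than all of them whenever $\epsilon=n^{-a}$ with $1/2<a<2$.

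**Table 1.** Running times for payoffs in $[-1,1]$, up to logarithmic factors. The example has $m=n$, $O(1)$ nonzeros per row and column, and $\epsilon=\Theta(1/n)$.

| Algorithm | Runtime | Example |
|---|---|---|
| Mirror prox [18] | $N/\epsilon$ | $n^2$ |
| Row and column sampling [11] | $(m+n)/\epsilon^2$ | $n^3$ |
| Variance reduction [7] | $N+\sqrt{N(m+n)}/\epsilon$ | $n^2$ |
| Coordinate sampling [8] | $N+L_2^2/\epsilon^2$ | $n^2$ |
| Coordinate variance reduction [8] | $N+\sqrt N L_2/\epsilon$ | $n^{3/2}$ |
| Ball acceleration, $m\ge n$ [6] | $mn+m(n/\epsilon)^{2/3}+n/\epsilon^2$ | $n^3$ |
| Matrix-vector method [16] | $\epsilon^{-2/3}$ products with $A$ and $A^\top$ | $\ge n^{5/3}$ |
| Interior point methods [3, 9] | $mn+\min(m,n)^{2.5}$, or about $(m+n)^\omega$ | $\ge n^2$ |
| **This paper** | $N+\Lambda(A)/\epsilon$ | $n$ |
| **This paper** | $N+\min_p(L_p/\epsilon)^{4p/(p+2)}$ | $n$ |

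#### 1.4.2 Sparsity Structure and Variance Reduction

The closest work is [8], which introduced entrywise variance reduction for games and related it to numerical sparsity. Cheap sparse updates with rate $1/\epsilon^2$ also appear in [17, 20].

Several of our ingredients have earlier sources:

- Coupled primal and dual sampling comes from [11, 17].
- Snapshots come from SVRG [15], and random refreshes of individual components appear in [14].
- Pulling the iterate toward its snapshot is used for games in [2, 7].
- Conservation laws for zero-sum flows are classical [1].
- Poisson clocks are used to analyze accelerated methods in [10].
- Our slightly biased multiplicative update is in the spirit of implicit exploration [21].
- Our cutting plane step builds an accuracy certificate in the sense of [19].

What is new is the pair of refresh rules above and the entrywise cancellation they produce.

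#### 1.4.3 Entrywise Sparsification

Numerically sparse matrices have good sparse approximations in spectral norm [4], so one might try to sparsify first. However, a matrix that preserves every payoff to within $\epsilon$ must keep every entry larger than $\epsilon$. This can leave about $L_1/\epsilon$ entries per row, and our bound in terms of $\Lambda$ then gives only $\tilde O(N+(L_1/\epsilon)^{3/2})$. We reach the exponent $4/3$ by resampling the small entries throughout the run, as in [13].

## 2 Sampling Techniques

This section defines our estimator and bounds its mean and variance. Proofs are in Appendix B.1.

### 2.1 Notation

A *splitting* of $A$ is a decomposition $A=H_1+\dots+H_K+E$ into matrices with disjoint supports, where $K\ge1$. We call the $H_k$ *heads* and $E$ the *tail*.

Let $V$ be the disjoint union of the column and row indices. Put $\nu=|V|=m+n$ and $\alpha=1/\nu$. For an $m\times n$ matrix $H$, define
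$$H^\circ=\begin{pmatrix}0&-H^\top\\ H&0\end{pmatrix},\qquad M=A^\circ .$$
An *arc* is an ordered pair $(u,v)$ with $M_{vu}\ne0$. It has *class $k$* if this entry comes from $H_k$, and otherwise it is a *tail arc*. The reverse of an arc is an arc of the same kind. Let $d_{uk}$ be the number of class $k$ arcs leaving $u$.

### 2.2 Sampling Lemmas

The first lemma adapts the numerical sparsity lemma of [13] to $\ell_p$ norms and divides the large entries by magnitude.

**Lemma 3 (Numerical Sparsity).** Let $p\in[2/3,2]$, $\theta\in(0,1)$ and $K=\lceil\log_2(1/\theta)\rceil$. In time $O(KN)$ we can find a splitting with
$$\Lambda(H_k)\le12L_p\,\theta^{1-3p/2}\ \text{ for all }k,\qquad L_2(E)^2\le L_p^2\,\theta^{2-p}.$$

The next lemma determines how often each arc is sampled.

**Lemma 4 (Sampling Weights).** Given a splitting and $\beta>0$, in time $\tilde O(KN)$ we can compute weights $\pi_{uv}$ on the arcs such that:

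(a) $\pi_{uv}\ge1000|M_{vu}|$ on every arc;

(b) $\pi_{uv}\pi_{vu}\ge10^6d_{uk}M_{vu}^2$ on arcs of class $k$;

(c) $\pi_{uv}\ge1000\beta M_{vu}^2$ on tail arcs;

(d) $\sum_v\pi_{uv}\le\Pi:=1000\big(3\sum_k\Lambda(H_k)+L_1(E)+\beta L_2(E)^2\big)$ for every $u$.

A *state* consists of an iterate $z\in\mathbb R^V$, snapshots $\bar z_1,\dots,\bar z_K\in\mathbb R^V$, and a rounded copy $\hat z$ of the iterate. We write $\bar z_{vk}$ for coordinate $v$ of $\bar z_k$. The state is *valid* if for all $v$ and $k$,
$$\alpha\le z_v\le\hat z_v\le4z_v,\qquad \alpha\le\bar z_{vk}\le4z_v .$$

Arc $(u,v)$ is sampled at rate $r_{uv}=\pi_{uv}\hat z_u$, and the value of the sample is
$$J_{uv}=\begin{cases}M_{vu}(z_u-\bar z_{uk})/r_{uv}&\text{on an arc of class }k,\\ M_{vu}z_u/r_{uv}&\text{on a tail arc.}\end{cases}$$
The refresh rate and the discrepancy of a snapshot coordinate are
$$\rho_{uk}=\frac1{d_{uk}}\sum_{v:\,(v,u)\text{ has class }k}r_{vu},\qquad h_{uk}=\left(\sqrt{z_u}-\sqrt{\bar z_{uk}}\right)^2,$$
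with $\rho_{uk}=0$ if $d_{uk}=0$.

**Lemma 5 (Stochastic Approximation of $Mz$).** In a valid state:

(a) $|J_{uv}|\le0.003$ on every arc;

(b) $\sum_ur_{uv}J_{uv}=\big(Mz-\sum_kH_k^\circ\bar z_k\big)_v$ for every $v$;

(c) $\displaystyle\sum_{(u,v)}r_{uv}z_vJ_{uv}^2\le\frac{9}{10^6}\sum_{u,k}\rho_{uk}h_{uk}+\frac{\|z\|_1^2}{1000\beta}$.

The state is updated by three routines.

> **Algorithm 1: `Send`$(u,v)$**
> Set $z_v\leftarrow\max\{\alpha,\ z_v/(1-J_{uv})\}$.

> **Algorithm 2: `Refresh`$(v,k)$**
> Replace both $z_v$ and $\bar z_{vk}$ by $\sqrt{z_v\bar z_{vk}}$.

> **Algorithm 3: `Repair`$(v)$**
> 1. While some $k$ has $\bar z_{vk}\ge4z_v$, call `Refresh`$(v,k)$. We call these refreshes *forced*.
> 2. If $z_v\ge\hat z_v$ or $z_v\le\hat z_v/4$, set $\hat z_v\leftarrow2z_v$.

A forced refresh raises $z_v$ and makes it equal to $\bar z_{vk}$. Hence each $k$ is used at most once in the loop, and `Repair` restores validity at $v$.

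## 3 Applications

We now use the estimator to solve games and linear programs. Proofs are in Appendix B.2.

### 3.1 Matrix Games

Our main routine is a continuous-time process, which we simulate exactly. Its inputs are $q\in\mathbb R^V$ and $\delta>0$, and its parameters are
$$U=1000(K+1)\ln\big(\nu(K+1)\big),\qquad T=U/\delta,\qquad\beta=16UT .$$

> **Algorithm 4: `Flow`$(q,\delta)$**
> 1. Compute the weights of Lemma 4. Set $z=\bar z_1=\dots=\bar z_K=\alpha\mathbf 1$ and $\hat z=2z$.
> 2. Maintain $g=q-\alpha M\mathbf 1+\sum_kH_k^\circ\bar z_k$. From time $0$, evolve the state as follows.
>    - Each coordinate drifts by $\dot z_v=g_vz_v$, except that it stays fixed when $z_v=\alpha$ and $g_v<0$.
>    - For each arc, at rate $r_{uv}$, call `Send`$(u,v)$ and then `Repair`$(v)$.
>    - For each $(v,k)$, at rate $\rho_{vk}$, call `Refresh`$(v,k)$ and then `Repair`$(v)$.
>    - Call `Repair`$(v)$ whenever the drift makes one of its tests true.
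> 3. Stop at the first time $t_*$ at which $t_*=T$ or, after all repairs that are due, $\|\hat z\|_1\ge U$.
> 4. Let $X_t=\int_0^t(z-\alpha\mathbf 1)\,dt'$. **Output** $(\xi,\tau)=(X_{t_*},t_*)/(\|X_{t_*}\|_1+t_*)$.

The next two lemmas show that both properties of the exact flow survive sampling.

**Lemma 6 (Coordinate Bound).** With probability at least $7/8$, we have $(MX_{t_*}+t_*q)_v\le U/100$ for all $v$.

To measure mass above the floor $\alpha$, define
$$\psi(a)=a-\alpha-\alpha\ln(a/\alpha)\ge0,\qquad \Psi=\sum_v\Big(\psi(z_v)+\sum_k\psi(\bar z_{vk})\Big).$$

**Lemma 7 (Mass Bound).** With probability at least $7/8$, we have $q^\top X_{t_*}\ge\Psi_{t_*}-U/16$.

All coordinates drift at once, but few of them need attention at any given time.

**Lemma 8 (Simulation Cost).** `Flow` can be simulated in expected time $\tilde O\big(K^{O(1)}(N+\Pi/\delta)\big)$.

**Theorem 9 (Flow Guarantee).** The output of `Flow` lies in $\Delta_{\nu+1}$. With probability at least $3/4$ it satisfies
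$$2\max_v(M\xi+\tau q)_v-q^\top\xi\le\delta .\tag{1}$$

Logarithmically many calls to `Flow` enforce the simplex constraints and give our general bound.

**Theorem 10 (Matrix Game Runtime).** Given a splitting of $A$, we can compute an $\epsilon$-approximate solution of the game (Definition 1) in expected time
$$\tilde O\left(K^{O(1)}\left(N+\frac{\sum_k\Lambda(H_k)}{\epsilon}+\frac{L_2(E)^2}{\epsilon^2}\right)\right).$$

Taking $K=1$ and $H_1=A$ gives $\tilde O(N+\Lambda(A)/\epsilon)$. The splitting of Lemma 3 gives our main result.

**Theorem 11 (Numerically Sparse Matrix Game Runtime).** For every $p\in[2/3,2]$, we can compute an $\epsilon$-approximate solution of the game in expected time $\tilde O\big(N+(L_p/\epsilon)^{4p/(p+2)}\big)$.

### 3.2 Linear Programming and Regression

The usual reductions to games preserve sparsity, because Definition 1 allows dense linear terms.

**Theorem 12 (Numerically Sparse Linear Programming Runtime).** Let $p\in[2/3,2]$.

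(a) We can compute an $\epsilon$-approximate solution of a linear program (Definition 2) in expected time $\tilde O\big(N+(R_xR_yL_p/\epsilon)^{4p/(p+2)}\big)$.

(b) We can minimize $\|Ax-b\|_\infty$ over $\|x\|_1\le R$, to additive error $\epsilon$, in expected time $\tilde O\big(N+(RL_p/\epsilon)^{4p/(p+2)}\big)$.

## Appendix A Preliminaries

### A.1 Supermartingales

We apply the following standard fact to `Flow`, frozen after time $t_*$.

**Lemma 13.** Consider finitely many event types $e$ with bounded predictable rates $r_e$ on $[0,T]$. Let $F$ be positive, bounded, adapted and right-continuous, with $F_0=1$, and absolutely continuous between finitely many jumps. Suppose that an event of type $e$ multiplies $F$ by at most $1+D_e$, where $D_e$ is bounded and predictable, and that no other jump increases $F$. If
$$\frac{d}{dt}\ln F+\sum_er_eD_e\le0$$
for almost all $t$, then $\Pr[\sup_tF_t\ge a]\le1/a$ for every $a>0$.

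**Proof.** Let $N_e$ count the events of type $e$. For $t_1<t_2$, the assumptions give
$$F_{t_2}-F_{t_1}\le\sum_e\int_{(t_1,t_2]}F_{t-}D_e\,(dN_e-r_e\,dt).$$
The integral of a bounded predictable process against a compensated counting process of bounded rate is a martingale [5]. So $F$ is a nonnegative supermartingale, and the claim is its maximal inequality. ∎

### A.2 Centroid Cuts

**Theorem 14 ([12]).** If the boundary of a half-plane passes through the centroid of a planar convex body, then the half-plane contains between $4/9$ and $5/9$ of the area of the body.

## Appendix B Proofs

### B.1 Sampling Techniques Proofs

**Proof of Lemma 3.** Write $L=L_p$, so every entry has magnitude at most $L$. Let $H_k$ contain the entries with magnitude in $(2^{-k}L,2^{1-k}L]$, and let $E$ contain the rest.

Each row and column of $H_k$ has at most $s_k=2^{kp}$ nonzeros. The spectral norm of a nonnegative matrix is at most its largest row or column sum, so
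$$\Lambda(H_k)\le s_k\cdot2^{1-k}L\cdot\sqrt{2s_k}=2\sqrt2\,L\,2^{k(3p/2-1)}.$$
The first claim follows because $2^k\le2/\theta$ and $0\le3p/2-1\le2$.

Entries of $E$ have magnitude at most $\theta L$. So each row or column $a$ of $E$ satisfies $\|a\|_2^2\le(\theta L)^{2-p}\|a\|_p^p\le L^2\theta^{2-p}$. ∎

**Proof of Lemma 4.** On tail arcs, set $\pi_{uv}=1000(|M_{vu}|+\beta M_{vu}^2)$. This gives (a) for these arcs, (c), and the last two terms of (d).

Now fix $k$ with $H_k\ne0$, and put $W_{uv}=|(H_k^\circ)_{uv}|\sqrt{d_{uk}+d_{vk}}$. The matrix $W$ is symmetric and nonnegative, with $\|W\|_2=\Lambda(H_k)$. Define
$$j=\lceil\log_2\nu\rceil,\qquad\sigma=\|W^j\mathbf 1\|_\infty^{1/j}>0,\qquad w=\sum_{i=0}^{j-1}(W/\sigma)^i\mathbf 1\ge\mathbf 1 .$$
Computing these takes $j$ products with $W$. We have $\sigma\le\nu^{1/(2j)}\|W\|_2\le2\Lambda(H_k)$, and
$$Ww/\sigma=w-\mathbf 1+(W/\sigma)^j\mathbf 1\le w .$$

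On arcs of class $k$, set
$$\pi_{uv}=1000\big(|M_{vu}|+W_{uv}w_v/w_u\big).$$
Then (a) holds, and $\pi_{uv}\pi_{vu}\ge10^6W_{uv}^2$ gives (b).

For (d), note that $\sum_vW_{uv}w_v/w_u\le\sigma\le2\Lambda(H_k)$. By Cauchy–Schwarz,
$$\sum_v|(H_k^\circ)_{uv}|\le\Big(d_{uk}\sum_v(H_k^\circ)_{uv}^2\Big)^{1/2}\le\Big(\sum_vW_{uv}^2\Big)^{1/2}\le\Lambda(H_k).$$
So class $k$ contributes at most $3000\Lambda(H_k)$ to $\sum_v\pi_{uv}$. ∎

**Proof of Lemma 5.** Validity gives $|z_u-\bar z_{uk}|\le3z_u\le3\hat z_u$, so (a) follows from Lemma 4(a). Part (b) is immediate from the definition of $J_{uv}$.

For (c), validity gives
$$(z_u-\bar z_{uk})^2=h_{uk}\big(\sqrt{z_u}+\sqrt{\bar z_{uk}}\big)^2\le9\hat z_uh_{uk}.$$
On an arc of class $k$, Lemma 4(b) and $z_v\le\hat z_v$ then yield
$$r_{uv}z_vJ_{uv}^2\le\frac{9z_vM_{vu}^2}{\pi_{uv}}\,h_{uk}\le\frac9{10^6}\cdot\frac{r_{vu}}{d_{uk}}\,h_{uk}.$$
Summing over these arcs gives the first term. On a tail arc, Lemma 4(c) gives $r_{uv}z_vJ_{uv}^2\le z_uz_v/(1000\beta)$, and summing gives the second term. ∎

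### B.2 Application Proofs

#### B.2.1 The Flow

We first record some facts about the process. The state is valid between events. Before time $t_*$ we have $\|z\|_1\le\|\hat z\|_1<U$. A call to `Send` at most doubles a coordinate, and a refresh only takes geometric means. Therefore, up to and including time $t_*$,
$$\alpha\le z_v,\ \bar z_{vk}\le2U .\tag{2}$$
All rates are bounded, and the proof of Lemma 8 shows that there are almost surely finitely many repairs.

Let $G=q+M(z-\alpha\mathbf 1)$. By Lemma 5(b) and the definition of $X_t$,
$$\sum_ur_{uv}J_{uv}=G_v-g_v,\qquad\int_0^tG\,dt'=MX_t+tq .\tag{3}$$

**Proof of Lemma 6.** Fix $v$ and define
$$F_t=\frac{\alpha^{K+1}}{z_v\prod_k\bar z_{vk}}\exp\Big(\int_0^tG_v\,dt'\Big),\qquad F_0=1 .$$
Refreshes preserve the denominator, so refreshes and repairs leave $F$ unchanged. A call to `Send`$(u,v)$ multiplies $F$ by at most $1-J_{uv}$. Between events, $\frac d{dt}\ln z_v\ge g_v$, so $\frac d{dt}\ln F\le G_v-g_v$. By (3), Lemma 13 applies.

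By a union bound, with probability at least $7/8$ we have $F_{t_*}\le8\nu$ for every $v$. In that case (2) and (3) give
$$(MX_{t_*}+t_*q)_v\le\ln(8\nu)+(K+1)\ln(2U\nu).$$

Put $a=\ln(\nu(K+1))\ge\ln4$. Then $\ln(8\nu)\le2a\le(K+1)a$ and $\ln(2U\nu)=\ln2000+a+\ln a\le7a$. The right side above is therefore at most $8(K+1)a\le U/100$. ∎

**Proof of Lemma 7.** Put $\eta=100/U$ and
$$F_t=\exp\left(\eta\Big(\Psi_t-q^\top X_t-\frac{Ut}{32T}\Big)\right),\qquad F_0=1 .$$
Before time $t_*$ we have $\eta z_v\le100$. We consider each way in which $F$ changes.

*Drift.* We have $\frac d{dt}\psi(z_v)=(z_v-\alpha)g_v$. This also holds when $z_v$ is held at $\alpha$, since both sides then vanish. Hence
$$\frac1\eta\,\frac d{dt}\ln F=(z-\alpha\mathbf 1)^\top(g-q)-\frac U{32T}.$$

*Samples.* Consider `Send`$(u,v)$ and write $J=J_{uv}$. Since $\psi$ is minimized at $\alpha$, taking the maximum with $\alpha$ cannot increase it. The increase in $\Psi$ is thus at most
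$$\frac{z_vJ}{1-J}+\alpha\ln(1-J)\le(z_v-\alpha)J+2z_vJ^2=:Y .$$
By Lemma 5(a), $|\eta Y|\le2\eta z_v|J|\le1$. Moreover $(\eta Y)^2\le400\eta z_vJ^2$. Using $e^a\le1+a+a^2$ for $|a|\le1$, we find that $F$ is multiplied by at most
$$1+\eta\big((z_v-\alpha)J+402z_vJ^2\big).$$

*Refreshes.* A call to `Refresh`$(v,k)$ preserves $\ln z_v+\ln\bar z_{vk}$, so it lowers $\Psi$ by exactly $h_{vk}$. In particular, repairs never increase $F$. A random refresh starts in a valid state, where $h_{vk}\le z_v$ and so $\eta h_{vk}\le100$. It multiplies $F$ by
$$e^{-\eta h_{vk}}\le\frac1{1+\eta h_{vk}}\le1-\frac{\eta h_{vk}}{101}.$$

We now add these contributions and use (3). The quantity in Lemma 13, divided by $\eta$, is at most
$$(z-\alpha\mathbf 1)^\top(G-q)+402\sum_{(u,v)}r_{uv}z_vJ_{uv}^2-\frac1{101}\sum_{v,k}\rho_{vk}h_{vk}-\frac U{32T}.$$
The first term is zero because $M$ is skew-symmetric. By Lemma 5(c), with $\|z\|_1\le U$ and $\beta=16UT$, the remaining terms total at most
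$$\Big(\frac{3618}{10^6}-\frac1{101}\Big)\sum_{v,k}\rho_{vk}h_{vk}+\Big(\frac{402}{16000}-\frac1{32}\Big)\frac UT\le0 .$$

By Lemma 13, $F_{t_*}\le8$ with probability at least $7/8$. In that case
$$\Psi_{t_*}-q^\top X_{t_*}\le\frac U{32}+\frac{U\ln8}{100}\le\frac U{16}.\qquad∎$$

**Proof of Lemma 8.** We describe the simulation and then count its operations.

*Storing the drift.* A *change at $v$* is a `Send` or `Refresh` acting on $z_v$, or a modification of $g_v$. Between changes at $v$,
$$z_v(t)=\max\{\alpha,\ z_v(t_0)e^{g_v(t-t_0)}\}.$$
We store $t_0$, $z_v(t_0)$, $g_v$ and $(X_{t_0})_v$. From these and the snapshots, $O(K)$ operations give the current value, its integral, and the next time the drift triggers `Repair`$(v)$. We keep the trigger times in a heap.

*Drawing events.* The rates depend only on $\hat z$, so they are piecewise constant. We draw each arc $(u,v)$ at rate $2r_{uv}$ and toss a fair coin. On heads we call `Send`$(u,v)$. On tails, if the arc has class $k$, we call `Refresh`$(v,k)$ with probability $1/d_{vk}$. This produces exactly the required rates.

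A binary tree of partial sums over the numbers $\hat z_u\sum_v\pi_{uv}$ samples $u$, and a static table of prefix sums then samples $v$. We also maintain $\|\hat z\|_1$. The waiting time to the next draw is exponential. If a heap event comes first, we process it and draw a new waiting time, which is valid by memorylessness. Each draw, change or update of $\hat z$ costs $O(K+\log\nu)$.

*Counting.* The total rate $\sum r_{uv}$ is at most $U\Pi$, so the expected number of draws is at most $2U\Pi T$. A call to `Refresh`$(v,k)$ causes at most $1+d_{vk}$ changes. Since $\sum_{v,k}d_{vk}\rho_{vk}\le U\Pi$, random refreshes cause $O(U\Pi T)$ changes in expectation.

The number $\bar z_{vk}$ starts at its minimum value $\alpha$. Each forced refresh divides it by at least $2$. By (2), each random refresh multiplies it by at most $2U\nu$. So for each $(v,k)$, the number of forced refreshes is at most $\log_2(2U\nu)$ times the number of random ones. The expected total number of changes is therefore $O(U\Pi T\log(U\nu))$.

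Between consecutive changes at $v$, the value $z_v$ is monotone and lies in $[\alpha,2U]$. It moves by a factor of $2$ between successive updates of $\hat z_v$. Each such interval therefore contains $O(\log(U\nu))$ updates, and the number of intervals is $\nu$ plus the number of changes.

Since $U\Pi T=U^2\Pi/\delta$ and initialization takes time $\tilde O(KN)$, the claim follows. ∎

**Proof of Theorem 9.** We have $X_{t_*}\ge0$, and $t_*>0$ almost surely, so the output lies in $\Delta_{\nu+1}$. With probability at least $3/4$, the conclusions of Lemmas 6 and 7 both hold. Then
$$2\max_v(MX_{t_*}+t_*q)_v-q^\top X_{t_*}\le\frac U{50}+\frac U{16}-\Psi_{t_*}.\tag{4}$$

If $t_*=T$, the right side is at most $U=\delta t_*$.

Otherwise $\|\hat z\|_1\ge U$ at time $t_*$, so $\|z\|_1\ge U/4$. The inequality $\ln a\le a/2$ gives $\psi(z_v)\ge z_v/2-\alpha$, and hence $\Psi_{t_*}\ge U/8-1$. As $U\ge1000$, the right side of (4) is negative.

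In both cases, dividing by $\|X_{t_*}\|_1+t_*$ gives (1). ∎

#### B.2.2 Matrix Games

**Proof of Theorem 10.** Every pair has gap at most $6B$, so assume $\epsilon<6B$. Put $\delta=\epsilon/8$.

Delete all tail entries of magnitude at most $\delta$. This changes the gap of any pair by at most $2\delta$, and it ensures $L_1(E)\le L_2(E)^2/\delta$. It now suffices to reach gap $6\delta$ for the modified matrix, which we still call $A$.

By Lemmas 4(d) and 8, one call to `Flow` takes expected time within the claimed bound. Condition (1) can be checked in time $O(N)$. We repeat each call until (1) holds, which multiplies its expected cost by at most $4/3$.

*Step 1: a Lagrangian oracle.* For $\zeta=(x,y,\tau)$, define
$$\Gamma(\zeta)=c^\top x+b^\top y+\max_i(Ax-\tau b)_i+\max_j(-A^\top y-\tau c)_j,$$
$$\phi(\zeta)=(\mathbf 1^\top x-\tau,\ \mathbf 1^\top y-\tau).$$
The function $\Gamma$ is convex, positively homogeneous and $2B$-Lipschitz in $\ell_1$. On $\Delta_n\times\Delta_m$ we have $\Gamma(x,y,1)=\mathrm{gap}(x,y)$.

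Given $\omega\in\mathbb R^2$, run `Flow` with $q=-(c+\omega_1\mathbf 1,\ b+\omega_2\mathbf 1)$. Write its output as $\zeta=(\xi,\tau)$ with $\xi=(x,y)$. Let $i$ range over row indices and $j$ over column indices. Expanding the definitions and applying (1) gives
$$\Gamma(\zeta)+\omega^\top\phi(\zeta)=\max_i(M\xi+\tau q)_i+\max_j(M\xi+\tau q)_j-q^\top\xi\le\delta .\tag{5}$$

*Step 2: cutting planes.* Let $\Omega_0=[-4B,4B]^2$. In round $l$, call the oracle at the centroid $\omega^l$ of $\Omega_{l-1}$ to obtain $\zeta^l$. If $\phi(\zeta^l)=0$, then $\bar\zeta=\zeta^l$ satisfies (6) below and we go to Step 3. Otherwise define
$$f_l(\omega)=\Gamma(\zeta^l)+\omega^\top\phi(\zeta^l),\qquad \Omega_l=\{\omega\in\Omega_{l-1}:f_l(\omega)\ge f_l(\omega^l)\}.$$
By Theorem 14, after $I=O(\log(2+B/\delta))$ rounds the area of $\Omega_I$ is less than $\delta^2/4$.

Suppose some $\omega^*\in\Omega_0$ had $f_l(\omega^*)\ge2\delta$ for all $l\le I$. Since $\|\phi(\zeta^l)\|_1\le2$, every $\omega\in\Omega_0$ with $\|\omega-\omega^*\|_\infty\le\delta/2$ would satisfy $f_l(\omega)\ge\delta\ge f_l(\omega^l)$, by (5). These points would all lie in $\Omega_I$, and they have area at least $\delta^2/4$. This is a contradiction, so $\max_{\omega\in\Omega_0}\min_lf_l(\omega)\le2\delta$.

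By the minimax theorem, some $\lambda\in\Delta_I$ satisfies $\sum_l\lambda_lf_l\le2\delta$ on all of $\Omega_0$. It is enough to impose this at the four corners. So $\lambda$ solves a linear program with $I$ nonnegative variables and five other constraints, and enumerating bases finds it in time polynomial in $I$.

Let $\bar\zeta=\sum_l\lambda_l\zeta^l$. Since $\Gamma$ is convex and $\phi$ is linear,
$$\Gamma(\bar\zeta)+4B\|\phi(\bar\zeta)\|_1\le2\delta .\tag{6}$$

*Step 3: normalization.* Write $\bar\zeta=(\bar x,\bar y,\bar\tau)\in\Delta_{\nu+1}$ and $\phi(\bar\zeta)=(\phi_1,\phi_2)$. Then
$$\bar\tau-\tfrac13=-\tfrac{\phi_1+\phi_2}3,\qquad\|\bar x\|_1-\tfrac13=\tfrac{2\phi_1-\phi_2}3,\qquad\|\bar y\|_1-\tfrac13=\tfrac{2\phi_2-\phi_1}3 .$$
Output $x=\bar x/\|\bar x\|_1$ and $y=\bar y/\|\bar y\|_1$, using any point of the simplex if a denominator is zero. The identities above give $\|\tfrac13(x,y,1)-\bar\zeta\|_1\le\tfrac43\|\phi(\bar\zeta)\|_1$. By the Lipschitz bound and (6),
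$$\tfrac13\,\mathrm{gap}(x,y)\le\Gamma(\bar\zeta)+\tfrac83B\|\phi(\bar\zeta)\|_1\le2\delta .\qquad∎$$

**Proof of Theorem 11.** Let $\gamma=L_p/\epsilon$. If $\gamma\le1$, take $K=1$, $H_1=0$ and $E=A$. Since $L_2\le L_p$, Theorem 10 gives time $\tilde O(N)$.

Otherwise apply Lemma 3 with $\theta=\gamma^{-2/(p+2)}$. Since $\gamma\le\nu^{3/2}B/\epsilon$, we have $K=\tilde O(1)$. Furthermore,
$$\frac{\Lambda(H_k)}\epsilon\le12\,\gamma^{1+\frac{3p-2}{p+2}}=12\,\gamma^{\frac{4p}{p+2}},\qquad\frac{L_2(E)^2}{\epsilon^2}\le\gamma^{2-\frac{4-2p}{p+2}}=\gamma^{\frac{4p}{p+2}}.$$
Theorem 10 now gives the claim. ∎

#### B.2.3 Linear Programming and Regression

**Proof of Theorem 12.** (a) Consider the payoff $c^\top x+y^\top(Ax-b)$ over $x,y\ge0$ with $\|x\|_1\le R_x$ and $\|y\|_1\le2R_y$. Rescale both vectors and give each player one slack coordinate. The result is a game as in Definition 1, whose matrix is $2R_xR_yA$ with a zero row and column appended. Theorem 11 solves it to gap $\epsilon$ in the stated time.

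Let $x$ be the resulting primal vector and put $\mu=\max\{0,\max_i(Ax-b)_i\}$. The value of the game is at most $\mathrm{OPT}$, so
$$c^\top x+2R_y\mu\le\mathrm{OPT}+\epsilon .$$
For an optimal dual solution $y^*$ with $\|y^*\|_1\le R_y$, duality gives
$$\mathrm{OPT}\le c^\top x+y^{*\top}(Ax-b)\le c^\top x+R_y\mu .$$
Together these imply $\mu\le\epsilon/R_y$ and $c^\top x\le\mathrm{OPT}+\epsilon$.

(b) Write $x=R(x^+-x^-)$ with $(x^+,x^-)\in\Delta_{2n}$. The objective $\|Ax-b\|_\infty$ is the maximum of $(y^+-y^-)^\top(Ax-b)$ over $(y^+,y^-)\in\Delta_{2m}$. This is a game with matrix
$$R\begin{pmatrix}A&-A\\-A&A\end{pmatrix},$$
whose rows and columns have $\ell_p$ norm at most $2^{1/p}RL_p$. Theorem 11 completes the proof. ∎
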